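# The condensation threshold of random $k$-SAT and the exact range of Belief Propagation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coja-Oghlan, Müller and Ravelomanana proved that Belief Propagation approximates the free energy of random $k$-SAT at positive temperature and clause density at most $2^k\log 2-10k$, *assuming* replica symmetry. For large $k$ we prove this assumption and find the exact density at which it, and Belief Propagation, start to fail. We also treat zero temperature. There we prove the replica symmetric formula for the number of satisfying assignments up to an exact threshold $\alpha_c=2^k\log2-\frac32\log 2+o_k(1)$, and show that it is false beyond.

## 1. Introduction

### 1.1 The model

The formula $\Phi_n(\alpha)$ has $n$ variables and $\mathrm{Po}(\alpha n)$ independent clauses, each on $k$ distinct uniform variables with uniform signs. Put $d=k\alpha$. For $\beta\in(0,\infty]$ let $\theta=1-e^{-\beta}$, and for $\sigma\in\{\pm1\}^n$ let
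$$\psi_a(\sigma)=1-\theta\,\mathbf 1\{\sigma\text{ violates }a\},\qquad w=\prod_a\psi_a,\qquad Z=\sum_\sigma w(\sigma),\qquad \mu=w/Z .$$
For $\beta=\infty$, $Z$ counts satisfying assignments; we take $\mu$ uniform if $Z=0$. *Replica symmetry* is the property
$$\mathbb E\,|\mathrm{Cov}_\mu(\sigma_1,\sigma_2)|\to0\qquad(n\to\infty).\tag{RS}$$

Belief Propagation (BP) starts from $m^0_{x\to a}\equiv\frac12$ and iterates
$$m^{t+1}_{a\to x}(s)\propto\sum_{\sigma\in\{\pm1\}^{\partial a}:\,\sigma_x=s}\psi_a(\sigma)\prod_{y\in\partial a\setminus x}m^t_{y\to a}(\sigma_y),\qquad m^{t+1}_{x\to a}(s)\propto\prod_{a'\in\partial x\setminus a}m^{t+1}_{a'\to x}(s).$$
Its marginals are $m_x^t\propto\prod_{a\in\partial x}m^t_{a\to x}$, with $m_x^0\equiv\frac12$. Its estimate of $\log Z$ is
$$\mathcal B_t=\sum_x\log\sum_s\prod_{a\in\partial x}m^t_{a\to x}(s)+\sum_a\log\sum_{\sigma\in\{\pm1\}^{\partial a}}\psi_a(\sigma)\prod_{x\in\partial a}m^t_{x\to a}(\sigma_x)-\sum_{a,\,x\in\partial a}\log\sum_s m^t_{a\to x}(s)m^t_{x\to a}(s).$$

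### 1.2 Previous results

The cavity method predicts that (RS) and the replica symmetric formula of [MZ] hold up to a *condensation threshold*, located at $2^k\log2-\frac32\log2+o_k(1)$ when $\beta=\infty$ [K+, MRS]. The satisfiability threshold is $2^k\log 2-\frac{1+\log2}2+o_k(1)$ [DSS].

* The main theorem of [CMR] states: for large $k$, $1\le\beta<\infty$ and $\alpha\le2^k\log2-10k$, **if** (RS) holds, then $\lim_t\limsup_n\frac1n\mathbb E|\mathcal B_t-\log Z|=0$. The same paper shows that, for large finite $\beta$, (RS) and BP fail between $2^k\log2-\frac32\log2+o_k(1)$ and the satisfiability threshold.
* Unconditionally, the replica symmetric formula was known at high temperature or low density [T, P1, MS], and for $\beta=\infty$ in the Gibbs uniqueness regime [C+].
* The best range I know for (RS) at $\beta=\infty$ is $\alpha\le2^k/k^{C}$ [CLWYY]. Recent sampling results have a range of the same form [HLY].
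* The Mézard–Parisi formula [P2, O] gives the free energy at finite $\beta$ as an infimum over hierarchies of all depths. It does not say where this infimum equals the replica symmetric value.
* Exact condensation thresholds were known for symmetric models, where the BP fixed point is constant, such as regular $k$-SAT and colouring [BC, CKPZ].

### 1.3 The result

A *star* consists of $N_+$ clauses of sign $+$ and $N_-$ clauses of sign $-$, where $N_\pm$ are independent $\mathrm{Po}(d/2)$. Each clause $a$ carries $k-1$ inputs, and all inputs are i.i.d. For inputs $b_{aj}\in[0,1]$ put
$$u_a(b)=\prod_{j<k}b_{aj},\qquad z_\pm(b)=\prod_{a\text{ of sign }\pm}(1-\theta u_a(b)),\qquad b'=\frac{z_+(b)}{z_+(b)+z_-(b)} .$$
Let $\mathcal T$ map the input law to the law of $b'$. The laws $\pi_t=\mathcal T^t\delta_{1/2}$ converge to a law $\pi=\pi_{\alpha,\beta}$ (Lemma 2.3). With inputs from $\pi$, and $\hat u$ a product of $k$ independent samples of $\pi$, define
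$$\mathfrak B(\alpha,\beta)=\mathbb E\log(z_++z_-)-(k-1)\alpha\,\mathbb E\log(1-\theta\hat u),\qquad s_{\rm tot}=\mathfrak B+\alpha\beta e^{-\beta}\,\mathbb E\frac{\hat u}{1-\theta\hat u}.\tag{1.1}$$
Here $\beta e^{-\beta}=0$ for $\beta=\infty$. These are the replica symmetric free energy and entropy.

Next we define the entropy of one cluster. Let $\mathcal N$ be the set of laws of pairs $(b,p)\in[0,1]^2$ such that $b\sim\pi$, $\mathbb E[p\mid b]=b$ and $(b,p)\overset d=(1-b,1-p)$. Think of $b$ as a prior marginal and $p$ as a posterior marginal. For a star with inputs from $\rho\in\mathcal N$, put
$$W=\frac{z_+(p)+z_-(p)}{z_+(b)+z_-(b)},\qquad p'=\frac{z_+(p)}{z_+(p)+z_-(p)},\qquad \int f\,d\mathcal R\rho=\mathbb E[Wf(b',p')].$$
This is the "$m=1$" recursion of [MRS]. Let $\rho^{\rm full}\in\mathcal N$ be the law with $p\in\{0,1\}$, and let $\mathcal R_\varepsilon\rho=(1-\varepsilon)\mathcal R\rho+\varepsilon\rho^{\rm full}$. The limit $\rho_\varepsilon=\lim_j\mathcal R_\varepsilon^j\rho^{\rm full}$ exists (Lemma 3.1). With $H$ the binary entropy in nats, set
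$$s_{\rm int}=\int_0^1\Big(\int H(p)\,d\mathcal R\rho_\varepsilon\Big)d\varepsilon,\qquad \Sigma(\alpha,\beta)=s_{\rm tot}-s_{\rm int}.$$

**Theorem.** There is an absolute constant $k_0$ such that the following holds for all $k\ge k_0$ and $\beta\in[1,\infty]$. The function $\Sigma(\cdot,\beta)$ is continuous and strictly decreasing on $I=[2^{k-1},3\cdot2^k]$, with a unique zero $\alpha_c=\alpha_c(k,\beta)$.

**(a)** If $\alpha<\alpha_c$, then (RS) holds, $\frac1n\log Z\to\mathfrak B(\alpha,\beta)$ in probability, and
$$\lim_{t\to\infty}\limsup_{n\to\infty}\frac1n\mathbb E|\mathcal B_t-\log Z|=0,\qquad\lim_{t\to\infty}\limsup_{n\to\infty}\mathbb E|m_1^t(1)-\mu(\sigma_1=1)|=0 .$$
For $\beta=\infty$, read $\max(Z,1)$ for $Z$ inside the expectation.

**(b)** If $\alpha_c<\alpha\le3\cdot2^k$, there is $\delta>0$ such that for every sufficiently large $t$, with high probability,
$$\log Z\le n(\mathfrak B-2\delta)\le\mathcal B_t-\delta n.$$
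If moreover $\beta<\infty$, then (RS) fails.

**(c)** Uniformly in $\beta\in[1,\infty]$,
$$\alpha_c=\frac{(1+o_k(1))\,2^k\log2}{1-(1+\beta)e^{-\beta}}\qquad\text{and}\qquad\alpha_c\ge2^k\log2-\tfrac32\log2-o_k(1).$$
Moreover $\alpha_c(k,\infty)=2^k\log2-\frac32\log2+o_k(1)$.

The conclusions of (a) also hold for $0<\beta<1$ and $\alpha<2^k$.

Thus the hypothesis of [CMR] is removed, their density range is extended to the optimal one, and $\beta=\infty$ is included.

We make no claim at $\alpha=\alpha_c$, nor about (RS) above $\alpha_c$ when $\beta=\infty$. We write $s_{\rm int}$ in area-theorem form, whereas [MRS] use a Bethe functional. We neither use nor prove the equality of these two expressions.

### 1.4 Method and credit

The proof has three main steps.

1. If two samples from $\mu$ are rarely close, then (RS) holds (Section 4).
2. If $\Sigma>0$, then *every* small Hamming ball has weight exponentially below $e^{n\mathfrak B}$ (Section 5).
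3. Hence the set of $\alpha<\alpha_c$ at which $\frac1n\log Z\to\mathfrak B$ is open as well as closed (Section 6).

Section 7 passes to $\beta=\infty$.

I use several known techniques, proving the forms I need:

* cavity contraction [T, P1, CMR] and pinning [M, RT];
* interpolation [FL, PT] and the Aizenman–Sims–Starr scheme [ASS, CP];
* cavity equations for posterior marginals [CKPZ];
* the area theorem [MMU] and the Bhattacharyya parameter from coding theory;
* the pair count of [AM].

Replacing a variable by shortened clauses, as in Section 7, also occurs in the work of Carenini and OpenAI on the satisfiability conjecture; see [P3].

**Conventions.** Throughout, $k$ is large and $\alpha\le3\cdot2^k$. In Sections 2 and 3, estimates in $k$ are uniform in $\alpha,\beta$, and $\tilde O$ hides powers of $k$. From Section 4 on, $k$ is fixed and constants may depend on it.

We work with clauses made of $k$ *independent* uniform literals. Up to total variation $o(1)$, the model of §1.1 is this model conditioned on no clause repeating a variable. That event has probability bounded away from $0$, so all convergence statements transfer. Conversely, our model arises from that of §1.1 by adding a tight number of clauses. For $\beta<\infty$ this preserves (RS), by Lemma 4.1(i) with $r=1,2$. So the failure of (RS) transfers too.

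## 2. The BP recursion

Write $h=\log\frac b{1-b}$ and $X=-\log(1-\theta u)$. The logit of $b'$ is then $\sum_a\pm X_a$, with independent uniform signs.

A law is *symmetric* if it is invariant under $b\mapsto1-b$. A symmetric law on $(0,1)$ is *tame* if $M:=\mathbb Ee^{2h}\le1+k^22^{-k}$. Since $M=\mathbb E\cosh 2h$ and $2b-1=\tanh(h/2)$, a tame law satisfies
$$\mathbb Eb^2\le \tfrac M4,\quad\mathbb Eb^j=2^{-j}(1+O(k^22^{-k}))\ \ (j\le4),\quad\mathbb E(1-b)^{-2}\le5,\quad\mathbb Ez_\pm(b)^{-2}\le e^{2d}.\tag{2.1}$$
If $U$ is a product of $k-2$, $k-1$ or $k$ independent tame variables, then $1-U\ge1-b_1$ gives
$$\mathbb E[U^j(1-U)^{-2}]=O(2^{-jk})\qquad(j\le4).\tag{2.2}$$

The next lemma drives the proof. It requires no tail bound on $p$.

**Lemma 2.1.** Let the inputs of a star be copies of $(b,p)\in(0,1)\times[0,1]$, where $b$ is tame, $\mathbb Ep=\frac12$ and $\mathbb Ep^2\le\frac12-k^{-2/3}$. Then
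$$\mathbb E\Big(\frac{z_\pm(p)}{z_\pm(b)}-1\Big)^2\le\frac1{100}\,\mathbb E(p-b)^2 .$$

*Proof.* Put $r=\frac{1-\theta u(p)}{1-\theta u(b)}$, $A_1=\frac d2\mathbb E(r-1)$ and $A_2=\frac d2\mathbb E(r-1)^2$. Telescoping gives
$$|r-1|\le\sum_j\frac{|p_j-b_j|\prod_{i<j}p_i\prod_{i>j}b_i}{1-u(b)}.$$
In the $j$-th term choose one index $i\ne j$. Bound its factor by $1$, and bound the denominator below by $1-b_i$. Minkowski's inequality yields
$$\mathbb E(r-1)^2\le5k^2(\tfrac12-k^{-2/3})^{k-3}\,\mathbb E(p-b)^2.$$
Hence $A_2\le o_k(1)\,\mathbb E(p-b)^2$.

Since $\mathbb Eu(p)=\mathbb Eu(b)$, we have $\mathbb E[(r-1)(1-\theta u(b))]=0$. Thus $\mathbb E(r-1)=\theta\,\mathbb E[(r-1)u(b)]$, and Cauchy–Schwarz gives $A_1^2\le\frac d2\mathbb E[u(b)^2]A_2\le A_2$. The quantity to be bounded equals
$$e^{2A_1+A_2}-2e^{A_1}+1=e^{2A_1}(e^{A_2}-1)+(e^{A_1}-1)^2\le4A_2.\qquad∎$$

**Lemma 2.2.** Let $b\in(0,1)$ and let $W_\pm\ge0$ be random variables. Put $W=bW_++(1-b)W_-$ and $\mathcal E=(W_+-1)^2+(W_--1)^2$. If $\mathbb EW>0$, then
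$$\mathbb E\Big[\frac W{\mathbb EW}\Big(\frac{bW_+}W-b\Big)^2\Big]\le\min(1,4\,\mathbb E\mathcal E).$$

*Proof.* The bound $1$ is clear, and $(W-1)^2\le\mathcal E$. If $\mathbb EW<\frac12$, then $4\mathbb E\mathcal E\ge1$. Otherwise it suffices to show $W(bW_+/W-b)^2\le2\mathcal E$.

If $W<\frac12$, the left side is at most $\frac12\le2\mathcal E$. If $W\ge\frac12$, it equals $b^2(1-b)^2(W_+-W_-)^2/W\le\mathcal E/4$. ∎

Put $\mathfrak A(\alpha,\beta)=\log2+\alpha\log(1-\theta2^{-k})$.

**Lemma 2.3.**

(i) The laws $\pi_t$ are tame and converge to a tame fixed point $\pi$ of $\mathcal T$. Both $\pi$ and $\mathfrak B$ are continuous in $(\alpha,\theta)$, including at $\theta=1$.

(ii) $\mathfrak B=\mathfrak A+\tilde O(4^{-k})$.

(iii) If $\beta<\infty$, then $\pi$ is the only symmetric fixed point of $\mathcal T$.

*Proof.* (i) For $v=1-\theta u$ we have $v^2+v^{-2}-2\le4u^2/(1-b_1)^2$. So for tame inputs,
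$$\mathbb E(z_+/z_-)^2=\exp\big(\tfrac d2\mathbb E[v^2+v^{-2}-2]\big)\le\exp\big(2dM(M/4)^{k-2}\big)\le1+k^22^{-k}.$$
Thus $\mathcal T$ preserves tameness.

By Lemma 2.1, and Lemma 2.2 with constant $W_\pm$, the map $\mathcal T$ contracts the squared Wasserstein-2 distance between tame laws by the factor $0.08$. The tame laws form a closed set, so $\pi_t\to\pi$ uniformly in $(\alpha,\theta)$. Each $\pi_t$ is continuous in these parameters, hence so is $\pi$. The integrands in (1.1) are uniformly integrable by (2.1).

(ii) Put $\vartheta=\theta2^{-k}$. By (2.1), (2.2) and $X\le u/\sqrt{1-u}$, we have $\mathbb EX^4=O(16^{-k})$. Up to errors $\tilde O(8^{-k})$ we also have
$$\mathbb EX=2\vartheta+2\vartheta^2,\qquad\mathbb EX^2=4\vartheta^2,\qquad\mathbb E\log(1-\theta\hat u)=-\vartheta-\vartheta^2/2.$$
Moreover $\mathbb Eh^2=d\,\mathbb EX^2$ and $\mathbb Eh^4=3(\mathbb Eh^2)^2+d\,\mathbb EX^4=\tilde O(4^{-k})$. Insert these in
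$$\mathbb E\log(z_++z_-)=\log2-\tfrac d2\mathbb EX+\mathbb E\log\cosh(h/2)\tag{2.3}$$
and use $\log\cosh(h/2)=h^2/8+O(h^4)$. This gives $\mathfrak B=\log2-\alpha(\vartheta+\vartheta^2/2)+\tilde O(4^{-k})$.

(iii) Let $p$ follow a symmetric fixed point, let $g$ be its logit, and let $v=\mathbb Eg^2=d\,\mathbb EX^2<\infty$. It suffices to show $\mathbb Ep(1-p)\ge k^{-2/3}$, because then the contraction in (i) applies to this law and $\pi$. This is clear if $v\le1$, so assume $v>1$.

The variable $g$ is a difference of two i.i.d. variables. Each lies, with probability at least $\frac12$, in a fixed interval of length $2\sqrt v$. For $t\le\sqrt v$, cut this interval into at most $3\sqrt v/t$ pieces of length at most $t$. Cauchy–Schwarz gives $\mathbb P(|g|\le t)\ge t/(12\sqrt v)$. Therefore
$$\mathbb E\min_{j<k}g_j^2\le\int_0^\infty2te^{-(k-1)t/(12\sqrt v)}dt+(11/12)^{k-2}v=O(v/k^2).$$
If some $g_j\le0$, then $X^2\le2u$. Otherwise $X\le\log2+\min_jg_j$. By sign symmetry, $\mathbb EX^2=O(2^{-k})(1+v/k^2)$.

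Hence $v=O(k)(1+v/k^2)$, so $v=O(k)$. It follows that $\mathbb P(|g|\le1)=\Omega(k^{-1/2})$, which suffices. ∎

For a literal $\ell$, let $b^t_\ell$ be the probability that $\ell$ is false under the BP marginal at time $t$.

**Lemma 2.4.** The empirical law of $(b_\ell^t)_\ell$ tends to $\pi_t$ in probability, and $\lim_t\limsup_n\mathbb E|\mathcal B_t/n-\mathfrak B|=0$.

*Proof.* The factor graph converges locally, in probability, to the Galton–Watson tree with $\mathrm{Po}(d)$ clauses per variable and $k-1$ children per clause. This gives the first claim.

The normalisations of the $m_{a\to x}^t$ cancel in $\mathcal B_t$, so drop them. By local convergence, the three sums divided by $n$ tend to
$$\mathbb E\log(z_++z_-),\qquad \alpha\,\mathbb E\log(1-\theta\hat u),\qquad k\alpha\,\mathbb E\log(1-\theta\hat u),$$
with each input drawn from $\pi_{t-1}$ or $\pi_t$.

The convergence holds in $L^1$. Indeed, $X\le\log2+|h_j|$ for any input $j$. By induction, each summand is at most a constant times the number of walks of length at most $2t+2$ from the corresponding vertex. These numbers have bounded second moments. Now let $t\to\infty$, using (2.1). ∎

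## 3. The complexity $\Sigma$

In this section $\alpha\in I$ and $\beta\ge1$. Given the $b$-inputs, $z_\pm(p)$ has mean $z_\pm(b)$. Hence $\mathcal R$ maps $\mathcal N$ to itself. Since $W\le2/z_+(b)$, (2.1) shows that $\mathcal R\rho$ is jointly weakly continuous in $(\theta,\rho)$, for $\rho$ with tame first marginal.

Write $\rho\preceq\rho'$ if $\int f\,d\rho\le\int f\,d\rho'$ for every continuous $f$ on $[0,1]^2$ that is convex in $p$.

**Lemma 3.1.** $\mathcal R$ preserves $\preceq$. The limit $\rho_\varepsilon$ exists and is the largest fixed point of $\mathcal R_\varepsilon$ in $\mathcal N$.

*Proof.* If $f$ is convex in $p$, then $Wf(b',p')$ is convex in $(z_+(p),z_-(p))$, being a perspective function. It is therefore convex in each single $p$-input. Replacing inputs one at a time proves monotonicity.

The law $\rho^{\rm full}$ is the largest element of $\mathcal N$. So its iterates decrease and dominate every fixed point. They converge because all their moments $\int b^ip^j$ are monotone, and the limit is a fixed point by continuity. ∎

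Put $\omega=\sqrt{p(1-p)/(b(1-b))}$ and $B(\rho)=\int\omega\,d\rho\le1$. Then
$$p(1-p)\le\omega/4,\qquad H(p)\le2\log2\,\sqrt{p(1-p)}\le\omega\log2.$$
With $r_a$ as in Lemma 2.1, we have $W\omega(b',p')=\prod_a\sqrt{r_a}$ and $\mathbb Er=1$. Therefore
$$B(\mathcal R\rho)=\exp\big(-d(1-\mathbb E\sqrt r)\big)=\exp\big(-\tfrac d2\mathbb E(1-\sqrt r)^2\big).\tag{3.1}$$

Call $\rho\in\mathcal N$ *polarised* if $\int p(1-p)\,d\rho\le16/k$. For polarised $\rho$,
$$\mathbb E(1-\sqrt r)^2\ge\tfrac{\theta^2}4\mathbb E(u(p)-u(b))^2=\tfrac{\theta^2}4\big((\mathbb Ep^2)^{k-1}-(\mathbb Eb^2)^{k-1}\big)=\Omega(2^{-k}).$$
So there is an absolute constant $c>0$ with
$$B(\mathcal R\rho)\le e^{-ck}\qquad\text{for all polarised }\rho.\tag{3.2}$$
By induction along the iteration, $\rho_\varepsilon$ is polarised. Hence $B(\rho_\varepsilon)\le e^{-ck}$ and $s_{\rm int}\le e^{-ck}$.

We now compare two densities $\alpha,\alpha'\in I$ at the same $\beta$. Laws and operators with a prime refer to $\alpha'$. We use Zolotarev's distance
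$$\zeta=\sup_{|f''|\le1}\Big|\int f(h)\,d(\pi-\pi')\Big|.$$
It is finite because $h$ is centred and square integrable under both laws.

**Lemma 3.2.**

(i) $\zeta=O(k4^{-k})|\alpha-\alpha'|$.

(ii) If $\rho,\rho'$ are polarised fixed points of $\mathcal R_\varepsilon,\mathcal R'_\varepsilon$, then
$$\Big|\int H\,d\mathcal R\rho-\int H\,d\mathcal R'\rho'\Big|\le o_k(1)\,2^{-k}|\alpha-\alpha'|.$$
In particular, all polarised fixed points of $\mathcal R_\varepsilon$ give the same value of $\int H\,d\mathcal R\rho$.

*Proof.* A star is a Poisson process of clauses. Interpolate linearly between its two intensity measures $\Lambda'$ and $\Lambda$. The derivative of an expectation $\mathbb EF$ is then
$$\mathbb E\int\big(F(\text{star}+a)-F(\text{star})\big)\,(\Lambda-\Lambda')(da).$$
If $U$ is the product of all but one of the $b$-inputs of a clause, and $h$ is the logit of the remaining one, direct differentiation gives
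$$X\le U/(1-U),\qquad|\partial_hX|\le U,\qquad|\partial_h^2X|\le2U.\tag{3.3}$$

(i) Let $h_0$ be the output logit of the current star. Averaged over the sign of the new clause, the increment is
$$G(X)=\tfrac12(f(h_0+X)+f(h_0-X))-f(h_0).$$
Here $G(0)=G'(0)=0$ and $|G''|\le1$. Thus $\mathbb E|G|=O(4^{-k})$ and $|\partial_h^2G(X)|\le3U^2/(1-U)$. Replacing the $k-1$ inputs one at a time and using (2.2), we get
$$\zeta\le O(4^{-k})|d-d'|+O(dk4^{-k})\,\zeta.$$
This proves (i).

(ii) Let $g$ be the logit of $p$, and define
$$\Delta(\rho,\rho')=\sup\Big\{\Big|\int\omega f_1(h)f_2(g)\,d(\rho-\rho')\Big|:\ \|f_1\|_{C^2},\|f_2\|_{C^1}\le1\Big\}.$$
Since $\omega=0$ under $\rho^{\rm full}$, we have $\Delta(\rho,\rho')\le\Delta:=\Delta(\mathcal R\rho,\mathcal R'\rho')\le2$.

Apply the interpolation to
$$F=\prod_a\sqrt{r_a}\;f_1\Big(\sum_a\pm X_a(b)\Big)f_2\Big(\sum_a\pm X_a(p)\Big).$$
By (3.1) and (3.2), $\prod_a\sqrt{r_a}$ has mean at most $e^{-ck}$ along the whole interpolation. The increment of $F$ is $G\prod_a\sqrt{r_a}$, where
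$$G=A(u(b))P(u(p))-A(0)P(0),\qquad A(u)=e^{X/2}\bar f_1(X),\quad P(u)=e^{-X/2}\bar f_2(X).$$
Here $X=-\log(1-\theta u)$, and $\bar f_i$ is a translate of $f_i$, possibly reflected. We have
$$|P|\le1,\qquad|P'(u)|\le\tfrac32(1-u)^{-1/2},\qquad|A'(u)|\le\tfrac32(1-u)^{-3/2}.$$
So $\mathbb E|G|=O(2^{-k})$ by (2.2).

Now vary one input $(b,p)$. Let $U$ and $\tilde U$ be the products of the other $b$'s and $p$'s, and let $K=(1-U)^{-1/2}$. By (3.3), $|A(Ub)|\le K$, and its first two $h$-derivatives are $O(UK)$. Write
$$P(\tilde Up)=P(0)+c_1p+P_0(p),\qquad P_0(0)=P_0(1)=0.$$
Then $|c_1|\le3\tilde U$ and $|P_0'(p)|\le5\tilde U(1-p)^{-1/2}$. Hence $|P_0(p)|\le10\tilde U\min(p,\sqrt{1-p})$.

In the affine part we may replace $p$ by $\mathbb E[p\mid b]=b$. This leaves a function of $h$ with second derivative $O((U+\tilde U)K)$. The remaining part is
$$\omega\cdot\Big[\sqrt{b(1-b)}\,A(Ub)\Big]\cdot\Big[P_0(p)/\sqrt{p(1-p)}\Big].$$
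The first bracket has $C^2$-norm $O(K)$ in $h$. The second has $C^1$-norm $O(\tilde U)$ in $g$, because $\partial_g=p(1-p)\partial_p$.

Since $\mathbb E[(U+\tilde U)K]=2\mathbb E[UK]=O(2^{-k})$, replacing one input changes $\mathbb EG$ by $O(2^{-k})(\zeta+\Delta)$. Altogether
$$\Delta\le e^{-ck}\big(O(k2^{-k})|\alpha-\alpha'|+O(k^2)(\zeta+\Delta)\big),$$
so $\Delta\le o_k(1)2^{-k}|\alpha-\alpha'|$.

Finally, $H(p)=\omega\cdot\sqrt{b(1-b)}\cdot H(p)/\sqrt{p(1-p)}$, and the last two factors have bounded $C^2$- and $C^1$-norm. ∎

**Corollary 3.3.** $\Sigma(\alpha,\beta)\to\Sigma(\alpha,\infty)$ as $\beta\to\infty$.

*Proof.* For $s_{\rm tot}$ use Lemma 2.3(i). Every limit point of $\rho_\varepsilon$ is a polarised fixed point at $\beta=\infty$. So Lemma 3.2(ii) and bounded convergence give the convergence of $s_{\rm int}$. ∎

**Proof of the first assertion of the Theorem and of (c).** Put $\kappa=1-(1+\beta)e^{-\beta}\in[1-2/e,1]$. By (2.3),
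$$s_{\rm tot}=\log2+\mathbb E\log\cosh(h/2)+\alpha J(\pi),$$
where
$$J(\pi)=\tfrac k2\mathbb E\log(1-\theta u)-(k-1)\mathbb E\log(1-\theta\hat u)+\beta e^{-\beta}\mathbb E\frac{\hat u}{1-\theta\hat u}=-\kappa2^{-k}+O(k4^{-k}).$$
Replacing inputs one at a time, (3.3) and (2.2) give $|J(\pi)-J(\pi')|=O(k^22^{-k})\zeta$. With Lemma 3.2 we obtain
$$\Sigma(\alpha',\beta)-\Sigma(\alpha,\beta)=-(\kappa+o_k(1))2^{-k}(\alpha'-\alpha),\qquad\Sigma(\alpha,\beta)=\log2-\kappa\alpha2^{-k}+o_k(1).$$
Since $\frac12<\log2<3(1-2/e)$, there is a unique zero, and the first formula in (c) holds.

Now let $\alpha=2^k\log2-c_0$ with $c_0$ fixed. Lemma 2.3(ii) gives
$$s_{\rm tot}\ge\tfrac12e^{-\beta}+2^{-k}\big(c_0-\tfrac12\log2+o_k(1)\big),$$
with equality if $\beta=\infty$. If $e^{-\beta}\ge k^{-3}$, this exceeds $s_{\rm int}\le e^{-ck}$.

Suppose $e^{-\beta}<k^{-3}$. Under $\rho_\varepsilon$, the event $\{p\ge1-k^{-4},\ b\le\frac23\}$ has probability at least $\frac12-e^{-\Omega(k)}$. If all $k-1$ inputs lie in it, then $r=O(k^{-3})$. So (3.1) gives $B(\mathcal R\rho_\varepsilon)\le(1+o_k(1))2^{-k}$, and hence
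$$s_{\rm int}\le(\log2+o_k(1))2^{-k}.$$
In both cases $\Sigma>0$ when $c_0>\frac32\log2$ and $k$ is large.

For $\beta=\infty$ and inputs from $\rho^{\rm full}$, we have $z_\pm(p)\in\{0,1\}$. Write $z_\pm=z_\pm(b)$. Lemma 3.1 and Jensen's inequality give
$$s_{\rm int}\ge\int H\,d\mathcal R\rho^{\rm full}=\log2\cdot\mathbb E\frac{2z_+z_-}{z_++z_-}\ge\log2\cdot e^{-\frac d2\mathbb EX-\mathbb E\log\cosh(h/2)}=(\log2-o_k(1))2^{-k}.$$
So $\Sigma(\alpha,\infty)=2^{-k}(c_0-\frac32\log2+o_k(1))$. ∎

## 4. Small overlap implies replica symmetry

Let $\nu$ be a probability measure on $\{\pm1\}^n$, and write $\nu(f)$ for expectations. Let $\chi_\ell$ be the indicator that the literal $\ell$ is false, and put $\nu_\ell=\nu(\chi_\ell)$. With Hamming distance, define
$$\mathrm{cor}\,\nu=\Big(n^{-2}\sum_{x,y}\mathrm{Cov}_\nu(\sigma_x,\sigma_y)^2\Big)^{1/2},\qquad\mathrm{ov}\,\nu=\nu^{\otimes2}\big(\mathrm{dist}(\sigma^1,\sigma^2)\le n/4\big).$$
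Then (RS) says that $\mathrm{cor}\,\mu\to0$ in probability. Writing $R_{12}=\sigma^1\cdot\sigma^2/n$, we have
$$\frac1n\sum_x\nu(\sigma_x)^2=\nu^{\otimes2}(R_{12})\le\tfrac12+\mathrm{ov}\,\nu.\tag{4.1}$$

**Lemma 4.1.**

(i) If $0\le f\le K$ and $\ell_1,\dots,\ell_r$ are independent uniform literals, then
$$\mathbb E\Big|\nu\Big(f\prod_i\chi_{\ell_i}\Big)-\nu(f)\prod_i\nu_{\ell_i}\Big|\le rK\sqrt{\mathrm{cor}\,\nu}.$$

(ii) Let $S$ consist of $j$ independent uniform variables, with $j$ uniform in $\{0,\dots,L-1\}$, and let $\sigma\sim\nu$. Then $\mathbb E[(\mathrm{cor}\,\nu(\cdot\mid\sigma_S))^2]\le1/L$.

(iii) Let $S$ contain each variable independently with probability $\varepsilon$. Then $\int_0^1\mathbb E[(\mathrm{cor}\,\nu(\cdot\mid\sigma_S))^2]\,d\varepsilon\le1/n$.

*Proof.* (i) The squared norm of the map $f\mapsto(\mathrm{Cov}(f,\sigma_x))_x$ on $L^2(\nu)$ is the top eigenvalue of the covariance matrix, which is at most $n\,\mathrm{cor}\,\nu$. This proves the case $r=1$. Iterate.

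(ii), (iii) Revealing $\sigma_y$ lowers the expected conditional variance of $\sigma_x$ by at least the expected square of their conditional covariance. So the quantity $\frac1n\sum_x\mathbb E\,\mathrm{Var}(\sigma_x\mid\sigma_S)\in[0,1]$ drops by at least $\mathbb E\,\mathrm{cor}^2$ with each new variable in (ii). In (iii), its $\varepsilon$-derivative is at most $-n\,\mathbb E\,\mathrm{cor}^2$. ∎

**Adding a variable.** Up to total variation $o(1)$, $\Phi_{n+1}$ arises from $\Phi_n$ by adding a variable $x$, together with $N_+$ clauses $\neg x\vee c$ and $N_-$ clauses $x\vee c$. Each $c$ consists of $k-1$ fresh uniform literals on the old variables.

Let $f_\pm(\sigma)\in[0,1]$ be the weight of the new clauses when $\sigma_x=\pm1$. Applying Lemma 4.1(i) one clause at a time gives, for any $\nu$,
$$\mathbb E\big|\nu(f_\pm)-z_\pm\big|\le kd\sqrt{\mathrm{cor}\,\nu},\qquad\text{where }z_\pm\text{ has inputs }\nu_\ell .\tag{4.2}$$

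**Lemma 4.2.** If $\beta<\infty$ and (RS) holds, then $\frac1n\mathbb E\log Z\to\mathfrak B$.

*Proof.* Let $\hat\pi_n$ be the empirical law of $(\mu_\ell)_\ell$, and let $\hat\pi$ be a subsequential limit in distribution. Adding $x$ changes the law of the old spins by a density at most $e^{\beta(N_++N_-)}$. By Lemma 4.1(i), $\hat\pi_{n+1}-\hat\pi_n\to0$ weakly, in probability.

By (4.2), given $\Phi_n$, the marginal of $x$ has asymptotically the law $\mathcal T\hat\pi_n$. By the symmetry among literals, given $\hat\pi_{n+1}$, it has the law $\hat\pi_{n+1}$. Hence
$$\mathbb E\Big[\Gamma(\hat\pi)\int f\,d(\hat\pi-\mathcal T\hat\pi)\Big]=0$$
for all continuous $\Gamma,f$. So $\hat\pi=\mathcal T\hat\pi$ almost surely, and Lemma 2.3(iii) gives $\hat\pi_n\to\pi$.

Let $\Phi^-$ consist of the clauses of $\Phi_{n+1}$ that avoid $x$. Its law is within total variation $o(1)$ of that of $\Phi_n$. Adding $\mathrm{Po}((k-1)\alpha+o(1))$ clauses to it gives exactly $\Phi_n$. By Lemma 4.1(i) and dominated convergence,
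$$\mathbb E\log\frac{Z(\Phi_{n+1})}{Z(\Phi^-)}\to\mathbb E\log(z_++z_-),\qquad\mathbb E\log\frac{Z(\Phi_n)}{Z(\Phi^-)}\to(k-1)\alpha\,\mathbb E\log(1-\theta\hat u).$$
Subtract and take Cesàro means. ∎

**Proposition 4.3.** Let $\beta\in(0,\infty]$. Suppose that $Z>0$ with high probability and $\mathrm{ov}\,\mu\to0$ in probability. Then (RS) holds, and $\limsup_n\mathbb E(\mu_\ell-b_\ell^t)^2\le4^{-t}$ for all $t$.

*Proof.* Take $S$ as in Lemma 4.1(ii). For an assignment $\tau$ of $S$, write $\mu(\tau)$ for its probability and $p^\tau_\ell=\mu(\chi_\ell\mid\tau)$. With $\ell$ uniform, put
$$D_n(t,L)=\mathbb E\sum_\tau\mu(\tau)(p_\ell^\tau-b_\ell^t)^2.$$
We claim that
$$D_{n+1}(t+1,L)\le\tfrac14D_n(t,L)+O(L^{-1/8})+o(1).\tag{4.3}$$

Call $\tau$ *bad* if $\mathrm{ov}\,\mu(\cdot\mid\tau)>\frac1{10}$. A bad $\tau$ has $\mu(\tau)^2\le10\,\mathrm{ov}\,\mu$. So the bad $\tau$ have total mass at most $2^L\sqrt{10\,\mathrm{ov}\,\mu}\to0$. For every other $\tau$, the numbers $(p_\ell^\tau)_\ell$ have mean $\frac12$ and, by (4.1), mean square at most $\frac25$.

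By Lemma 2.4, given $\Phi_n$ we can couple a uniform literal $\ell$ with $b\sim\pi_t$ so that $\mathbb E|b-b_\ell^t|\to0$. Add the variable $x$, drawing each literal of its clauses together with its $b$. This produces a star with tame inputs $b$ and output $b'$.

With high probability $x\notin S$, and the depth-$(2t+2)$ neighbourhood of $x$ is a tree. Hence $m^{t+1}_x(1)=b'+o(1)$ in probability.

Let $\mu'$ be the new Gibbs measure and $W_\pm(\tau)=\mu(f_\pm\mid\tau)/z_\pm(b)$. With a common normalisation,
$$\mu'(\tau,\sigma_x=1)\propto\mu(\tau)\,b'W_+(\tau),\qquad\mu'(\tau,\sigma_x=-1)\propto\mu(\tau)(1-b')W_-(\tau).$$
By symmetry, $D_{n+1}$ may be evaluated at $x$. Lemma 2.2, applied with $\tau\sim\mu$, gives
$$D_{n+1}(t+1,L)\le\mathbb E\min\Big(1,4\sum_{\pm}\sum_\tau\mu(\tau)(W_\pm(\tau)-1)^2\Big)+o(1)\le\mathbb E\min(1,8E_1)+8\,\mathbb EE_2+o(1),$$
where
$$E_1=\sum_\pm\sum_\tau\mu(\tau)\frac{|\mu(f_\pm\mid\tau)-z_\pm(p^\tau)|}{z_\pm(b)^2},\qquad E_2=\sum_\pm\sum_\tau\mu(\tau)\Big(\frac{z_\pm(p^\tau)}{z_\pm(b)}-1\Big)^2.$$

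By Cauchy–Schwarz, (2.1), (4.2) and Lemma 4.1(ii),
$$\mathbb E\min(1,8E_1)\le\mathbb E\sqrt{8E_1}=O(L^{-1/8}).$$
The bad $\tau$ contribute $o(1)$ to $\mathbb EE_2$, by (2.1). For the other $\tau$, the inputs $(b,p^\tau_\ell)$ are i.i.d. given $(\Phi_n,S,\tau)$, and Lemma 2.1 applies. So $\mathbb EE_2\le\frac2{100}D_n(t,L)+o(1)$. This proves (4.3).

It follows that $\limsup_L\limsup_nD_n(t,L)\le4^{-t}$. Jensen's inequality gives the claim on marginals. For uniform variables $x,y$, the law of total covariance gives
$$\mathbb E|\mathrm{Cov}_\mu(\sigma_x,\sigma_y)|\le L^{-1/2}+4D_n(t,L).$$
Letting $n$, then $L$, then $t$ tend to infinity proves (RS). ∎

## 5. The heaviest cluster

Let $Z^{\max}$ be the largest $w$-weight of a Hamming ball of radius $4n/k$. At a finite inverse temperature $\beta'$ put
$$\phi_n(\alpha,\beta')=\tfrac1n\mathbb E\log Z,\qquad\phi_n^{\max}(\alpha,\beta')=\tfrac1n\mathbb E\log Z^{\max}.$$
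Both are nonincreasing in $\beta'$. One clause changes $\log Z$ and $\log Z^{\max}$ by at most $\beta'$. So both functions are $\beta'$-Lipschitz in $\alpha$. By Azuma's inequality and Poisson tail bounds, deviations of order $n$ from the mean are exponentially unlikely.

In this section fix $\alpha\in I$ and $\beta\in[1,\infty]$. The objects $\pi,\mathfrak B,\Sigma,\mathcal R$ refer to $(\alpha,\beta)$.

**Proposition 5.1.**

(A) If $\Sigma<0$, then $\limsup_n\phi_n(\alpha,\beta')<\mathfrak B$ for some finite $\beta'\le\beta$.

(B) If $\Sigma>0$, then $\limsup_n\phi^{\max}_n(\alpha,\beta')<\mathfrak B$ for some finite $\beta'\le\beta$.

If the conclusion fails, we construct a replica symmetric measure and compute its entropy in two ways.

### Step 1: interpolation with a tilt towards heavy balls

Fix a finite $\beta'\le\beta$, put $\theta'=1-e^{-\beta'}$, and let $s,\gamma\in[0,1]$. Let $w$ be the product of

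* $\mathrm{Po}((1-s)\alpha n)$ clause factors at inverse temperature $\beta'$, and
* $\mathrm{Po}(sdn)$ unary factors $1-\theta'u\chi_\ell$, where $\ell$ is uniform and $u$ is a product of $k-1$ independent samples of $\pi$.

Define
$$Y_\sigma=\sum_{\tau:\,\mathrm{dist}(\sigma,\tau)\le8n/k}w(\tau),\qquad Z_\gamma=\sum_\sigma w(\sigma)Y_\sigma^\gamma,\qquad\nu(\sigma)=\frac{w(\sigma)Y_\sigma^\gamma}{Z_\gamma},$$
$$\varphi(s,\gamma)=\tfrac1n\mathbb E\log Z_\gamma-s(k-1)\alpha\,\mathbb E\log(1-\theta'\hat u).$$

Adding a factor $\psi$ multiplies each $Y_\sigma^\gamma$ by a number in $[e^{-\gamma\beta'},1]$. So it changes $\log Z_\gamma$ by $\log\nu(\psi)+O(\gamma\beta')$.

Let $q_l=\int b^l\,d\pi$, and let $Q_l$ be the fraction of literals that are false in all of $\sigma^1,\dots,\sigma^l$. Differentiating the Poisson means and expanding the logarithms gives
$$\partial_s\varphi=\mathrm{Rem}(s)+O(\gamma\beta'),\qquad\mathrm{Rem}(s)=\alpha\sum_{l\ge1}\frac{\theta'^l}l\,\mathbb E\,\nu^{\otimes l}\big(Q_l^k-kq_l^{k-1}Q_l+(k-1)q_l^k\big).\tag{5.1}$$
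By strict convexity, each bracket is positive unless $Q_l=q_l$, when it vanishes.

The value $\varphi(1,0)$ is the expression (1.1) for $\mathfrak B$, with $\theta'$ in place of $\theta$ and the same $\pi$. By (2.1) it equals $\mathfrak B+O(\theta-\theta')$. Also $Z_\gamma\le Z_0^{1+\gamma}$. Hence
$$\varphi(s,0)\le\mathfrak B+O(\theta-\theta'),\qquad\varphi(s,\gamma)\le(1+\gamma)\varphi(s,0).\tag{5.2}$$

### Step 2: a replica symmetric measure

Suppose the conclusion of (A), respectively (B), fails. For $j=1,2,\dots$ let $\beta'=\min(\beta,j)$, and choose $n=n_j\ge e^j$ and $\gamma$ so that

* in case (A): $\phi_n(\alpha,\beta')\ge\mathfrak B-e^{-j}$ and $\gamma=0$;
* in case (B): $\phi^{\max}_n(\alpha,\beta')\ge\mathfrak B-e^{-j}$ and $\gamma=j^{-2}$.

Limits are now taken as $j\to\infty$. At $s=0$ we have $Z_\gamma\ge(Z^{\max})^{1+\gamma}$. So in both cases
$$\varphi(0,0)\ge\mathfrak B-e^{-j},\qquad\varphi(0,\gamma)\ge(1+\gamma)(\mathfrak B-e^{-j}).$$
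Since $\gamma\beta'\le1/j$, (5.1) and (5.2) give $\int_0^{j^{-2}}\mathrm{Rem}(s)\,ds=O(j^{-3})$. Fix $s\le j^{-2}$ with $\mathrm{Rem}(s)=O(1/j)$. For this $s$ the same relations give
$$\tfrac1n\mathbb E\log Z_0\to\mathfrak B,\qquad\tfrac1n\mathbb E\big[(1+\gamma)\log Z_0-\log Z_\gamma\big]=O(j^{-3}).\tag{5.3}$$

As $\mathrm{Rem}(s)\to0$, we have $Q_l\to q_l$ in probability for each $l$. Now $\nu^{\otimes l}(Q_l)$ is the $l$-th empirical moment of $(\nu_\ell)_\ell$. Moreover $Q_2=(1+R_{12})/4$ and
$$(\mathrm{cor}\,\nu)^2=\tfrac14\nu^{\otimes4}\big((R_{13}-R_{14}-R_{23}+R_{24})^2\big).$$
Therefore, in probability,
$$\mathrm{cor}\,\nu\to0,\qquad\text{and the empirical law of }(\nu_\ell)_\ell\text{ tends to }\pi.\tag{5.4}$$

Add a variable $x$, together with clauses and unary factors involving it, at the same Poisson intensity per tuple of literals and per literal as before. Keep the radius $8n/k$. Write $w^*,Y^*,Z^*_\gamma,\nu^*$ for the new objects. The new model is invariant under permutations and negations of all $n+1$ variables.

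If $N$ factors were added, then $e^{-\beta'N}\le Y^*_{(\sigma,\pm1)}/Y_\sigma\le2$. So $\mathbb E\log Z_0$ and $\mathbb E\log Z_\gamma$ change by $O(j)$, and (5.3) holds for the new model too.

Up to total variation $o(1)$, the new factors are the clauses described before (4.2), at inverse temperature $\beta'$. Thus, uniformly in $\sigma$,
$$\nu^*(\sigma,\pm1)=(1+o(1))\frac{\nu(\sigma)f_\pm(\sigma)}{\nu(f_++f_-)}\le K\nu(\sigma).\tag{5.5}$$
Here $o(1)$ is in probability. The random variable $K$ depends only on the factors, and it is tight by (4.2) and (5.4).

With $\mu^*=w^*/Z^*_0$, the second part of (5.3) reads
$$\mathbb E\,\mathrm{KL}(\nu^*\|\mu^*)+\gamma\,\mathbb E\,\nu^*\big(\log(Z_0^*/Y^*_\sigma)\big)=O(nj^{-3}).\tag{5.6}$$
Both terms are nonnegative.

### Step 3: the entropy of $\nu^*$ is $n\,s_{\rm tot}+o(n)$

Let $V(\sigma)$ be the number of violated clauses. The Shannon entropy of $\nu^*$ satisfies
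$$\mathrm{Ent}\,\nu^*=\log Z_0^*-\mathrm{KL}(\nu^*\|\mu^*)-\nu^*(\log w^*).$$
The unary factors contribute $O(\beta'sn)=o(n)$ in expectation. Hence
$$\mathbb E\,\mathrm{Ent}\,\nu^*=n\mathfrak B+\beta'\,\mathbb E\nu^*(V)+o(n).\tag{5.7}$$

Suppose $\beta<\infty$. Let $v$ be the $\nu^*$-probability of violating a fresh random clause. Mecke's formula for Poisson processes gives
$$\mathbb E\nu^*(V)=(1+o(1))\,\alpha n\,\mathbb E\frac{e^{-\beta}v}{1-\theta v}.$$
By (5.4), (5.5) and Lemma 4.1(i), $v\to\hat u$ in distribution.

Suppose $\beta=\infty$, so that $\beta'=j$. The Gibbs variational principle gives
$$\mathrm{Ent}\,\nu^*-\tfrac j2\nu^*(V)\le\log\sum_\sigma e^{-jV(\sigma)/2}.$$
The right side has mean at most $n\phi_n(\alpha,j/2)+O(jsn+j)$, which is at most $n\mathfrak B+o(n)$ by (5.2). Comparing with (5.7) gives $j\,\mathbb E\nu^*(V)=o(n)$.

In both cases,
$$\tfrac1n\mathbb E\,\mathrm{Ent}\,\nu^*\to s_{\rm tot}.\tag{5.8}$$

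### Step 4: posterior marginals form a fixed point

Let $S$ contain each of the $n+1$ variables independently with probability $\varepsilon$, and let $\xi=\sigma_{S\setminus x}$. Differentiating $\mathbb E\,\mathrm{Ent}(\sigma_S)$ in $\varepsilon$ and using symmetry gives the area formula
$$\frac{\mathbb E\,\mathrm{Ent}\,\nu^*}{n+1}=\int_0^1\eta_j(\varepsilon)\,d\varepsilon,\qquad\eta_j(\varepsilon)=\mathbb E\,\nu^*\big[H(\nu^*(\sigma_x=1\mid\xi))\big].\tag{5.9}$$

Since $\sum_j1/n_j<\infty$, Lemma 4.1(iii) shows that, for almost every $\varepsilon$, $\mathrm{cor}\,\nu(\cdot\mid\xi)\to0$ in probability when $\sigma\sim\nu$. Fix such an $\varepsilon>0$. By (5.5), events about the old spins that have vanishing probability under $\nu$ also have vanishing probability under $\nu^*$.

Let $\hat\rho$ be the empirical law of $(\nu_\ell,\nu(\chi_\ell\mid\xi))$ over the $2n$ old literals, with $\sigma\sim\nu$. Pass to any subsequence along which $\hat\rho$ converges in distribution, to a random law $\rho$.

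Then $\rho\in\mathcal N$ almost surely. Symmetry is automatic, and the first marginal is $\pi$ by (5.4). For continuous $f$, the integral $\int f(b)(p-b)\,d\hat\rho$ is the conditional mean given $\xi$ of
$$\frac1{2n}\sum_\ell f(\nu_\ell)(\chi_\ell-\nu_\ell).$$
This variable is centred and has $\nu$-variance $O(\mathrm{cor}\,\nu)$. Hence $\mathbb E[p\mid b]=b$ under $\rho$.

Apply (4.2) to $\nu$ and to $\nu(\cdot\mid\xi)$, and use (5.5) and $\theta'\to\theta$. In probability,
$$\nu^*(\sigma_x=1)=b'+o(1),\qquad\frac{\nu^*(\xi,\sigma_x=\pm1)}{\nu(\xi)}=\frac{z_\pm(p)}{z_+(b)+z_-(b)}+o(1).$$
Here the inputs $(b,p)$ are conditionally i.i.d. with law $\hat\rho$. The ratio is at most $K$, and the event that $K$ is large has small probability. So we may pass to expectations. For continuous $\Gamma$ and $f$,
$$\mathbb E\,\nu^*\big[\Gamma(\hat\rho)\,f\big(\nu^*(\sigma_x=1),\nu^*(\sigma_x=1\mid\xi)\big)\big]\to\mathbb E\Big[\Gamma(\rho)\int f\,d\mathcal R\rho\Big].\tag{5.10}$$
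If the second argument of $f$ is $\mathbf 1\{\sigma_x=1\}$ instead, the same computation gives $\rho^{\rm full}$ in place of $\mathcal R\rho$. So conditioning on $\sigma_S$ instead of $\xi$ gives $\mathcal R_\varepsilon\rho$.

Let $\hat\rho^*$ be the empirical law of $(\nu_\ell^*,\nu^*(\chi_\ell\mid\sigma_S))$ over all $2n+2$ literals. On the old spins:

* the density of $\nu^*$ with respect to $\nu$ is at most $2K$;
* the density of $\nu^*(\cdot\mid\sigma_S)$ with respect to $\nu(\cdot\mid\xi)$ is at most $2K\nu(\xi)/\nu^*(\sigma_S)$.

The second bound is tight, because $\nu(\xi)/\nu^*(\sigma_S)$ has $\nu^*$-mean at most $2$. By Lemma 4.1(i), $\hat\rho^*-\hat\rho\to0$ weakly, in probability under $\nu^*$.

By symmetry, given $\hat\rho^*$, the pair $(\nu^*(\sigma_x=1),\nu^*(\sigma_x=1\mid\sigma_S))$ has law $\hat\rho^*$. Also $\hat\rho$ converges to $\rho$ in distribution under $\nu^*$, by (5.10) with $f=1$. Therefore
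$$\mathbb E\Big[\Gamma(\rho)\int f\,d(\rho-\mathcal R_\varepsilon\rho)\Big]=0$$
for all $\Gamma,f$. Together with (5.10) for $f=H(p)$, this gives
$$\rho=\mathcal R_\varepsilon\rho\ \text{ almost surely},\qquad\eta_j(\varepsilon)\to\mathbb E\int H\,d\mathcal R\rho.\tag{5.11}$$

### Step 5: the contradiction

*Case (A).* By (5.11) and Lemma 3.1, $\liminf_j\eta_j(\varepsilon)\ge\int H\,d\mathcal R\rho_\varepsilon$. Fatou's lemma, (5.8) and (5.9) give $s_{\rm tot}\ge s_{\rm int}$. This contradicts $\Sigma<0$.

*Case (B).* We show that $\rho$ is polarised. By (5.6) and Markov's inequality, $\sigma\sim\nu^*$ lies with high probability in
$$\mathcal G=\{\sigma:Y^*_\sigma\ge Z_0^*e^{-n/\sqrt j}\}.$$
Let $\mathcal C\subseteq\mathcal G$ be maximal subject to pairwise distances exceeding $16n/k$. The balls of radius $8n/k$ around its points are disjoint, so $|\mathcal C|\le e^{n/\sqrt j}$. Every point of $\mathcal G$ is within distance $16n/k$ of $\mathcal C$.

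The set $S$ is independent of $\sigma$ and $\mathcal C$. By Hoeffding's inequality and a union bound, with high probability every $\tau\in\mathcal C$ disagrees with $\sigma$ on $\varepsilon\,\mathrm{dist}(\sigma,\tau)+O(nj^{-1/5})$ points of $S$.

Let $\hat\sigma\in\mathcal C$ have the fewest disagreements with $\sigma$ on $S$. Then $\mathrm{dist}(\hat\sigma,\sigma)\le16n/k+o(n)$ with high probability. Since $\hat\sigma$ is determined by the factors, $S$ and $\sigma_S$,
$$\int\min(p,1-p)\,d\hat\rho^*\le\frac{\nu^*(\mathrm{dist}(\hat\sigma,\sigma)\mid\sigma_S)}{n+1}\le\frac{16}k+o(1)$$
in probability. So $\rho$ is almost surely polarised.

By (5.11) and Lemma 3.2(ii), $\eta_j(\varepsilon)\to\int H\,d\mathcal R\rho_\varepsilon$. This holds along the full sequence, because the subsequence was arbitrary. Bounded convergence, (5.8) and (5.9) give $s_{\rm tot}=s_{\rm int}$. This contradicts $\Sigma>0$, and Proposition 5.1 is proved. ∎

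**Proof of Theorem (b).** Here $\Sigma<0$, and $Z$ is nonincreasing in the inverse temperature. The bounds follow from Proposition 5.1(A), concentration and Lemma 2.4. For finite $\beta$, (RS) then fails by Lemma 4.2. ∎

## 6. Proof of (a) for finite $\beta$

For $\beta<1$, read $\alpha_c$ as $2^k$ in this section.

Call a weight function $w$ *$y$-diffuse* if every $0\le w'\le w$ of total mass at least $e^{ny}$ satisfies $\mathrm{ov}(w'/\sum w')\le1/n$. This property survives adding clauses and raising $\beta$.

**Lemma 6.1.** Let $\beta\in(0,\infty]$ and $\alpha<\alpha_c$. There are a finite $\beta'\le\beta$, a number $y<\mathfrak B(\alpha,\beta)$ and $\delta>0$ with the following property. Uniformly for $|\alpha'-\alpha|\le\delta$, the formula $\Phi_n(\alpha')$ at inverse temperature $\beta'$ is $y$-diffuse with probability $1-O(n^{-2})$.

*Proof.* Take $\beta'=\beta$ if $\beta$ is finite, and $\beta'$ large otherwise. By Lemma 2.3(ii) we may assume that $\mathfrak A:=\mathfrak A(\alpha,\beta')<\mathfrak B(\alpha,\beta)+0.01$.

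Condition on the number of clauses. It is $\alpha n+O(n^{2/3})$ with probability $1-O(n^{-2})$. Two assignments at distance $xn$ both violate a random clause with probability $2^{-k}(1-x)^k$. So the sum of $w(\sigma)w(\tau)$ over such pairs has conditional mean at most $e^{n(2\mathfrak A+G(x))+o(n)}$, where
$$G(x)=H(x)-\log2+1.01\,\alpha\theta^22^{-k}e^{-kx}.$$
For $4/k\le x\le1/4$ we have $G(x)\le H(\frac14)-\log2+3.03e^{-4}<-0.07$.

We claim that $\limsup_n\phi^{\max}_n(\alpha,\beta')<\mathfrak B(\alpha,\beta)$. If $\alpha\theta^2\le2^{k-1}$, then $G(x)<-0.07$ also for all $x\le8/k$. Since $(Z^{\max})^2$ is at most the sum over pairs within distance $8n/k$, Jensen's inequality gives $\limsup_n\phi_n^{\max}\le\mathfrak A-0.035$. Otherwise $\beta\ge1$, $\alpha\in I$ and $\Sigma>0$, and Proposition 5.1(B) gives the claim.

Choose $y<\mathfrak B(\alpha,\beta)$ larger than both $\limsup_n\phi_n^{\max}$ and $\mathfrak A-0.01$. Let $Q$ be the sum of $w(\sigma)w(\tau)$ over pairs at distance in $[4n/k,n/4]$. With probability $1-O(n^{-2})$, concentration gives $Z^{\max}\le e^{ny-\Omega(n)}$, and Markov's inequality gives $Q\le e^{2ny-\Omega(n)}$. By Lipschitz continuity, this holds uniformly for densities near $\alpha$.

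Any $w'$ as in the definition then satisfies
$$\mathrm{ov}\Big(w'/\sum w'\Big)\le Z^{\max}e^{-ny}+Qe^{-2ny}\le1/n.\qquad∎$$

Now let $\beta<\infty$, and put
$$\mathcal A=\{\alpha\in[0,\alpha_c):\phi_n(\alpha,\beta)\to\mathfrak B(\alpha,\beta)\}.$$
This set contains $0$. It is closed in $[0,\alpha_c)$, because the $\phi_n$ are uniformly Lipschitz and $\mathfrak B$ is continuous.

Let $\alpha\in\mathcal A$, and take $y$ from Lemma 6.1. For all $\alpha'$ near $\alpha$ we have $\liminf_n\phi_n(\alpha',\beta)>y$. So with high probability $Z\ge e^{ny}$, and then $\mathrm{ov}\,\mu\le1/n$. Proposition 4.3 gives (RS) and the claim on marginals at $\alpha'$. Lemma 4.2 gives $\alpha'\in\mathcal A$.

So $\mathcal A$ is also open, and $\mathcal A=[0,\alpha_c)$. Concentration gives $\frac1n\log Z\to\mathfrak B$ in $L^1$, and Lemma 2.4 completes the proof. ∎

## 7. Proof of (a) for $\beta=\infty$

Fix $\alpha<\alpha_c(k,\infty)$. Take $\beta'$ and $y$ from Lemma 6.1, and fix $y'$ with $y<y'<\mathfrak B(\alpha,\infty)$.

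For $\beta\in[\beta',\infty)$ and $\lambda\in[0,1]$, define the *mixed* formula $\Phi^{\beta,\lambda}$ as follows. Each clause of $\Phi_n(\alpha)$ is independently hard with probability $\lambda$, and otherwise has inverse temperature $\beta$.

For a formula $\Psi$ and a hard clause $c$ of any length, put
$$F(\Psi)=\max(\log Z(\Psi),ny'),\qquad C(\Psi,c)=F(\Psi)-F(\Psi\wedge c).$$
This cost is nonnegative and $O(n)$. The cost of a clause is at most the cost of each of its literals.

**Lemma 7.1.** For a uniform literal $\ell$,
$$\lim_{T\to\infty}\limsup_n\sup_{\beta,\lambda}\mathbb E\big(C(\Phi^{\beta,\lambda},\ell)-T\big)_+=0.$$

*Proof.* **A family closed under fixing variables.** Let $\Psi(j,s)$ be the following mixed formula on $n-j$ variables. Consider $k$-tuples whose entries are literals or the false constant $\bot$. Each tuple with $i$ entries $\bot$ occurs as a clause $\mathrm{Po}(\alpha n(2n)^{-k}s^i)$ times, independently. Then $\Psi(0,0)=\Phi^{\beta,\lambda}$.

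We use only $0\le s\le j\le\log^2n+1$. Put
$$e_j(T)=\sup_{\beta,\lambda,\ s\le j}\mathbb E\big(C(\Psi(j,s),\ell)-T\big)_+.$$

**Long clauses are much cheaper than literals.** The full-length clauses of $\Psi=\Psi(j,s)$ form a random formula of density $\alpha-o(1)$. So $\Psi$ is $y$-diffuse with probability $1-O(n^{-2})$.

If $C(\Psi,\ell)>4$, then $\log Z(\Psi)>ny'\ge(n-j)y$, and $\ell$ is true with Gibbs probability below $e^{-4}$. For diffuse $\Psi$, (4.1) shows that at most a third of the literals are like this. So for a random clause $c$ of length at least $k-2$, and for $T'\ge4$,
$$\mathbb E\big(C(\Psi,c)-T'\big)_+\le3^{3-k}e_j(T')+O(1/n).\tag{7.1}$$

**A literal costs no more than a few long clauses.** Let $\Psi^0$ arise from $\Psi(j,s)$ by deleting the variable of $\ell$ and all its clauses. Let $\Psi^1$ arise by setting $\ell$ to true. Then $Z(\Psi)\le2Z(\Psi^0)$ and $Z(\Psi\wedge\ell)=Z(\Psi^1)$.

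The pair $(\Psi^0,\Psi^1)$ is distributed as the endpoints of the increasing Poisson process $(\Psi(j+1,s'))_{s\le s'\le s+1}$. So $C(\Psi,\ell)$ is at most $\log2$ plus the sum of the costs of the clauses arriving in this process. A soft clause costs no more than its hard version.

The total arrival rate is at most $d/2+o(1)\le k2^{k+1}$. Clauses shorter than $k-2$ arrive at rate $O(n^{-2}\log^4n)$, so their expected total cost is $o(1)$.

Let $N\sim\mathrm{Po}(k2^{k+1})$. Since $k2^{k+1}3^{3-k}\le\frac12$, (7.1) yields, uniformly for $j\le\log^2n$,
$$e_j(T)\le\mathbb E(\log2+NT'-T)_++\tfrac12e_{j+1}(T')+o(1).\tag{7.2}$$

Take $T=T'=4$ and iterate up to $j=\lfloor\log^2n\rfloor$, where $e_j=O(n)$. This bounds $\limsup_ne_j(4)$ by a constant independent of $j$. So the numbers $\bar e_j=\lim_T\limsup_ne_j(T)$ are bounded.

Letting $T\to\infty$ and then $T'\to\infty$ in (7.2) gives $\bar e_j\le\frac12\bar e_{j+1}$. Hence $\bar e_0=0$. ∎

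We now harden the clauses. If $c_{\rm soft}$ is the soft version of $c$, then
$$Z(\Psi\wedge c_{\rm soft})\le Z(\Psi\wedge c)+e^{-\beta}Z(\Psi).$$
Consequently
$$0\le F(\Psi\wedge c_{\rm soft})-F(\Psi\wedge c)\le\log\big(1+e^{C(\Psi,c)-\beta}\big)\le e^{-\beta/2}+\big(C(\Psi,c)-\beta/2\big)_+.$$
The derivative $-\partial_\lambda\mathbb EF(\Phi^{\beta,\lambda})$ is $\alpha n$ times the mean of this difference, for $\Psi=\Phi^{\beta,\lambda}$ and a fresh random clause $c$. By Lemma 7.1,
$$\lim_{\beta\to\infty}\limsup_n\tfrac1n\mathbb E\big[F(\Phi^{\beta,0})-F(\Phi^{\beta,1})\big]=0.$$
The bracket is nonnegative, and $\Phi^{\beta,1}$ is the hard formula.

By Corollary 3.3, $\alpha<\alpha_c(k,\beta)$ for all large finite $\beta$; this is trivial if $\alpha\le2^{k-1}$. For such $\beta$, Section 6 gives $\frac1n\log Z(\Phi^{\beta,0})\to\mathfrak B(\alpha,\beta)$. Also $\mathfrak B(\alpha,\beta)\to\mathfrak B(\alpha,\infty)>y'$ as $\beta\to\infty$.

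Therefore, for the hard formula, $F/n\to\mathfrak B(\alpha,\infty)$ in probability. Since this limit exceeds $y'$, also $\frac1n\log Z\to\mathfrak B(\alpha,\infty)$ in probability.

In particular, with high probability $Z\ge e^{ny}$, so $\mathrm{ov}\,\mu\le1/n$ by Lemma 6.1. Proposition 4.3 gives (RS) and the claim on marginals. Since $\frac1n\log\max(Z,1)$ is bounded, Lemma 2.4 gives the claim on $\mathcal B_t$. This completes the proof of the Theorem. ∎
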